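\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=1.2in,vmargin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\half}{\tfrac12}
\newcommand{\tw}[1]{{}^{\tau}\!#1}

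\title[Equivariant factorization of periods]{Galois equivariant factorization of arithmetic automorphic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the arithmetic automorphic periods for $GL_n$ over a CM field are products of local periods, equivariantly under the whole group $\Aut(\C)$. No regularity or non-vanishing hypothesis is needed. The constant in the factorization lies in the compositum of the rationality field and the reflex field, which need not contain the Galois closure of the CM field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper proves Lin's conjecture on the factorization of arithmetic automorphic periods in its fully Galois equivariant form, for every cohomological weight.

The question goes back to Shimura \cite{Shi}. He predicted that the Petersson norm of an arithmetic form on a quaternion algebra over a totally real field is, up to an algebraic number, a product of invariants indexed by the split real places. Harris \cite{Har93} and Yoshida \cite{Yos} proved this under local hypotheses.

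Now let $F$ be a CM field with maximal totally real subfield $F^+$, and let $\Sigma$ be a CM type. Let $\Pi$ be a cohomological conjugate self-dual cuspidal representation of $GL_n(\A_F)$. Suppose that $\Pi$ descends to a unitary group of each signature $I:\Sigma\to\{0,\dots,n\}$. The period $P^{(I)}(\Pi)$ is the Petersson norm of an arithmetic holomorphic form in such a descent.

\begin{conj}[Lin]\label{conj}
There are non-zero numbers $P^{(s)}(\Pi,\sigma)$ such that, for every $I$, the quotient of $P^{(I)}(\Pi)$ by $\prod_{\sigma\in\Sigma}P^{(I(\sigma))}(\Pi,\sigma)$ is algebraic and equivariant under $\Aut(\C)$.
\end{conj}

Lin \cite{Lin17} proved the factorization up to a number field $E(\Pi)$ when $\Pi$ is $6$-regular, or $2$-regular and subject to a non-vanishing hypothesis on central $L$-values. The recent version \cite{Lin26} works with unitary groups in place of similitude groups and has the same regularity bounds. It proves equivariance under $\Aut(\C/F^{Gal})$, where $F^{Gal}$ is the Galois closure of $F$, and leaves equivariance under $\Aut(\C)$ to future work.

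An arbitrary $\tau\in\Aut(\C)$ permutes the infinite places. It carries the Shimura variety of signature $I$ to one of signature $\tw I=I\circ\tau^{-1}$, defined on the CM type $\tau\Sigma$. In Section \ref{specify} we normalize the periods, compatibly with this conjugation, as positive numbers which depend only on $(\Pi,I)$. Let $P^{(s)}(\Pi,\sigma)$ be the period for the signature equal to $s$ at $\sigma$ and to $0$ elsewhere. Let $\Q(\Pi,I)$ be the compositum of the rationality field of $\Pi$ and the reflex field of $I$. Our main result is the following (see Theorem \ref{final}).

\begin{thm}\label{mainintro}
Conjecture \ref{conj} is true. More precisely, the numbers
\[
c(\Pi,I)=\frac{P^{(I)}(\Pi)}{\prod_{\sigma}P^{(I(\sigma))}(\Pi,\sigma)}
\]
satisfy $\tau(c(\Pi,I))=c(\tw\Pi,\tw I)$ for all $\tau\in\Aut(\C)$. In particular $c(\Pi,I)$ is a totally positive element of $\Q(\Pi,I)$.
\end{thm}

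The period $P^{(I)}(\Pi)$ is itself defined only up to totally positive elements of $\Q(\Pi,I)$, so one cannot ask for a smaller field. For example, suppose that $F$ contains an imaginary quadratic field $K$, that $\Sigma$ is induced from $K$, that $I$ is constant and that $\Q(\Pi)\subset K$. Then $c(\Pi,I)$ is a \emph{rational number}, whatever the degree of $F^{Gal}$. This does not follow from \cite{Lin17,Lin26} even for very regular $\Pi$.

We deduce the theorem from a statement which also applies to endoscopic forms, and which does not require descents in all signatures (see Theorem \ref{complete}).

\begin{thm}\label{relintro}
Let $\Pi$ be a cohomological isobaric sum of conjugate self-dual cuspidal representations. Let $f_1,\dots,f_r,f'_1,\dots,f'_r$ be arithmetic holomorphic forms in descents of $\Pi$. Suppose that at each infinite place the signatures of the $f_i$ are a permutation of those of the $f'_i$. Then for all $\tau\in\Aut(\C)$,
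\[
\tau\Big(\prod_i\frac{\|f_i\|^2}{\|f'_i\|^2}\Big)=\prod_i\frac{\|\tw f_i\|^2}{\|\tw f'_i\|^2}.
\]
\end{thm}

Lin's proof expresses $P^{(I)}(\Pi)$ through a value of $L(s,\Pi\otimes\eta)$ for a Hecke character $\eta$. In small weight this value is central and may vanish. The formula also involves an archimedean integral, which in \cite{GuL} is known only to lie in $F^{Gal}$. We do not use this formula, and we compute no archimedean integral.

We first factorize the central values $L(\half,A\times B^\vee)$ equivariantly, for $A$ and $B$ of any ranks. To do so we enlarge $A$ and $B$ to a pair of Eisenstein representations of $GL_N\times GL_{N-1}$. The added summands are cuspidal representations of large rank, for which non-vanishing can be proved, and non-unitary characters, for which it is automatic. Two opposite mirabolic subgroups provide vectors for which the Rankin--Selberg integral converges and is a cup product. We then restrict holomorphic forms from $U(n)$ to $U(n-1)$ and argue by induction on $n$, using the Ichino--Ikeda formula. All the unknown archimedean constants are products over the infinite places, so they can be absorbed in the local periods.

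Several ideas come from earlier work. Exchanging infinity types at one place is Lin's method. Cross ratios of Rankin--Selberg values were studied by Chen \cite{Che}. Theorem \ref{RS} extends the cup product formula of \cite{GH,GrL}, where the larger representation is cuspidal. The Ichino--Ikeda formula was applied to periods in \cite{Har13,GHL}. Non-vanishing by restriction to a subgroup is used in \cite{HL,Zha}, and the isolation of one orbit in a Poincar\'e series in \cite{PSP}.

As in \cite{Lin17}, we use the classification of automorphic representations of unitary groups \cite{Mok,KMSW}. We prove nothing about integral refinements such as the conjecture in \cite{IP}.

\section{Preliminaries}

\subsection{Basic notation}

A \emph{family} is a map $\Aut(\C)\to\C^\times$. It is \emph{trivial} if it has the form $\tau\mapsto\tau(c)$ with $c\in\C^\times$. If such a family depends only on $\tau|_E$, for a number field $E$, then $c\in E$. Let $\cP$ be the group of families modulo the trivial ones, \emph{written additively}. It is divisible. An identity in $\cP$ is the same as a relation which is equivariant under all of $\Aut(\C)$.

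We write $L^S$ for an Euler product outside a finite set $S$ containing the infinite and the ramified places. Conjugating the representations turns an $L$-value into a family, provided that no conjugate vanishes. We denote its class by brackets. The unramified Euler factors which occur below give trivial families, so these classes do not depend on $S$.

A \emph{type} of rank $n$ and parity $\epsilon\in\{0,\half\}$ is a collection $a=(a_\sigma)_{\sigma\in\Sigma}$ of $n$-element subsets of $\epsilon+\Z$. The elements $a_{\sigma,1}>\dots>a_{\sigma,n}$ are the \emph{weights} at $\sigma$. The type is \emph{$\kappa$-regular} if consecutive weights differ by at least $\kappa$. It is \emph{$\kappa$-remote} if moreover all weights exceed $\kappa$. A representation of $GL_n(\A_F)$ has type $a$ if its component at $\sigma$ is induced from the characters $z^k\bar z^{-k}$, $k\in a_\sigma$.

A \emph{block} is a cuspidal representation which has a type and is a finite order twist of a conjugate self-dual one. Blocks are tempered at all places \cite{Car}. Every type of rank one is the type of a conjugate self-dual character. A \emph{regular sum} is an isobaric sum of blocks whose types have the same parity and are disjoint at each place.

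If $A$ is a block of parity $\epsilon$, there is a block $\tw A$ such that the Satake parameters of $\tw A|\cdot|^\epsilon$ are the conjugates of those of $A|\cdot|^\epsilon$ \cite[Th\'eor\`eme 3.13]{Clo}. Its weights at the embedding $\tau\sigma$ are those of $A$ at $\sigma$.

Let $\cR_\epsilon$ be the free abelian group on the blocks of parity $\epsilon$. Let $\cL_\epsilon$ be the group of collections $(x_\sigma)_{\sigma\in\Sigma}$ of divisors on the set $\epsilon+\Z$, all of the same degree. Taking types gives a surjection $\cR_\epsilon\to\cL_\epsilon$, $x\mapsto x_\infty$. We call $x$ \emph{null} if $x_\infty=0$. A basis of $\cL_\epsilon$ consists of one type $a^0$ of rank one and of the \emph{moves}
\[
e_{\sigma,k}=(k-\half)-(k+\half)\qquad(\sigma\in\Sigma,\ k\in\epsilon+\half+\Z),
\]
where the right side is a divisor placed at $\sigma$. For a type $a$ of rank $n$ we have
\begin{equation}\label{split}
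a=na^0+\sum_\sigma(a_\sigma-na^0_\sigma),
\end{equation}
and the term indexed by $\sigma$ is a combination of moves at $\sigma$.

A function with values in $\cP$ is \emph{local} in certain archimedean data if it has the form $\sum_\sigma c_\sigma$, where $c_\sigma$ depends only on the components at $\sigma$ of these data. A function of the ranks is local. By \eqref{split}, so is a homomorphism on $\cL_\epsilon$.

A block $A$ \emph{pairs with} a block $B$ of the other parity if $L^S(\half,A\times B^\vee)\ne0$. This relation is symmetric. For sums or sets of blocks, we require it of every pair of blocks which occurs.

\subsection{Whittaker periods of Eisenstein representations}

We call a representation of $GL_N(\A_F)$ \emph{admissible} if it has the form
\[
\Pi=\Ind\big(\chi_1|\cdot|^t\otimes\dots\otimes\chi_r|\cdot|^t\otimes A_1\otimes\dots\otimes A_s\big),\qquad r\geq 0,
\]
subject to the following conditions. The characters $\chi_i$ and the blocks $A_j$ form a regular sum with weights in $\frac{N-1}2+\Z$. The number $t\ge N$ is an integer. Each weight of a $\chi_i$ is at distance more than $t$ from the other weights at the same place.

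The local components of $\Pi$ are then irreducible and generic. At a finite place, the two parts are essentially tempered and their cuspidal supports are not linked. At an infinite place, each quotient $z^p\bar z^q$ of two inducing characters has $pq<0$. Moreover $\Pi_\infty$ is cohomological for an algebraic coefficient system $\cF$. Its lowest cohomology is a line, in degree $q_N=[F^+:\Q]N(N-1)/2$; see \cite[\S1.1]{JLS}. Put
\[
Y_N=GL_N(F)\backslash GL_N(\A_F)/\R_{>0}K_\infty K,
\]
where $K_\infty$ is maximal compact and $K$ is a variable neat level.

\begin{lem}\label{eis}
Eisenstein series embed $\Pi$ in the space of automorphic forms, and the Whittaker coefficient is injective on the image. The induced map from $\Pi_f$ to $\varinjlim_K H^{q_N}(Y_N,\cF)$ is an isomorphism onto the generalized eigenspace of the unramified Hecke algebra.
\end{lem}

\begin{proof}
The inducing datum $\rho$ is essentially tempered, with exponent in the closed positive chamber. Its factors have disjoint weights, so none is an unramified twist of another. Hence the global intertwining operators and the Eisenstein series are holomorphic at $\rho$ \cite{MW89}. The constant term shows that the Eisenstein map is injective. The Whittaker coefficient is a product of Jacquet integrals divided by finite non-zero $L$-values at $1$ and $1+t$. It is therefore non-zero, hence injective.

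The cohomology is computed by automorphic forms \cite{Fra}. By the classification theorem of Jacquet and Shalika and \cite[\S1]{FS}, the generalized eigenspace in the space of automorphic forms is spanned by the derivatives of our Eisenstein series. The constant term identifies it with $\Ind(\rho\otimes\C[\mathfrak a])$, where $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup modulo $\R_{>0}$. Now apply \cite[III.3.3]{BW}. Since $H^*(\mathfrak a,\C[\mathfrak a])$ is $\C$, placed in degree zero, the inclusion $\Ind(\rho)\subset\Ind(\rho\otimes\C[\mathfrak a])$ is an isomorphism on cohomology in the lowest degree.
\end{proof}

Fix an additive character $\psi$ of $\A_F/F$. For each infinite place and each representation which occurs there, fix a generator of the lowest cohomology of the Whittaker model. We obtain a map $\Theta_\Pi$ from the Whittaker model of $\Pi_f$ to cohomology.

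Let $t_\tau\in\widehat\Z^\times$ be the cyclotomic character of $\tau$. As in \cite[\S1.3]{Lin17}, put
\[
\tw W(g)=\tau\big(W(\mathrm{diag}(t_\tau^{1-N},\dots,t_\tau^{-1},1)g)\big).
\]
The group $\Aut(\C)$ acts on cohomology through the coefficients, and $\tw\Pi$ is again admissible. By Lemma \ref{eis} and Schur's lemma there is a family $p$ such that
\[
\Theta_{\tw\Pi}(\tw W)=p(\tau)\,\tau(\Theta_\Pi(W)).
\]
Its class is the \emph{Whittaker period} $p(\Pi)$. Translation by a diagonal matrix of signs shows that it serves equally for $\psi^{-1}$. Let $g(\Pi)$ be the class of $\tau\mapsto\tau(\xi_\Pi(t_\tau))^{-1}$, where $\xi_\Pi$ is the central character. The same formula defines a homomorphism $g$ on $\cR_\epsilon$.

\subsection{Special values for $GL_N\times GL_{N-1}$}

Let $\Pi_1$ and $\Pi_2$ be admissible of ranks $N$ and $N-1$, and suppose that one of them is unitary. They are in \emph{good position} if $\cF_1\otimes\cF_2$ has a non-zero $GL_{N-1}$-invariant linear form. This means that, at every complex embedding, the negatives of the exponents of $\Pi_2$ interlace the exponents of $\Pi_1$.

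\begin{thm}\label{RS}
If $(\Pi_1,\Pi_2)$ is in good position and $L^S(\half,\Pi_1\times\Pi_2)\ne0$, then all the conjugate values are non-zero, and
\[
[L^S(\half,\Pi_1\times\Pi_2)]=p(\Pi_1)+p(\Pi_2)+g(\Pi_2)+\sum_\sigma C_\sigma(\Pi_{1,\sigma},\Pi_{2,\sigma}),
\]
where $C_\sigma\in\cP$ depends only on the indicated components.
\end{thm}

\begin{proof}
Write $G=GL_N$ and $H=GL_{N-1}\subset G$.

\emph{Step 1: a projector.} Choose two finite places $u\ne u'$ at which $\Pi_1$ and $\Pi_2$ are unramified. Let $M\subset G$ be the group of matrices with last row $(0,\dots,0,1)$, and let $R$ be the upper unipotent subgroup. Over the residue field of $u$, the representation of $M$ induced from a generic character of $R$ is irreducible and has rational character. It has no non-zero vector fixed by the unipotent radical of a standard maximal parabolic subgroup. Regard its central idempotent as a measure $e_u$ on $M(\cO_u)$. Let $e_{u'}$ be the image under $g\mapsto{}^tg^{-1}$ of the analogous measure at $u'$. Put $e=e_ue_{u'}$.

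Let $X$ be a non-zero proper subspace of $F^N$, and let $R_X$ be the unipotent radical of its stabilizer. For $g\in G(\A_{F,f})$, call $(X,g)$ \emph{marked} if $g_u^{-1}X_u$ lies in the hyperplane $x_N=0$, or if $g_{u'}^{-1}X_{u'}$ contains the last basis vector. In the first case $g_u^{-1}R_Xg_u$ is conjugate under $H(\cO_u)$ to a standard unipotent radical. The second case is dual. Therefore
\begin{equation}\label{cusp}
\int_{R_X(F)\backslash R_X(\A_F)}(e\phi)(xg_\infty g)\,dx=0\qquad\text{if $(X,g)$ is marked,}
\end{equation}
for every smooth left $R_X(F)$-invariant function $\phi$.

\emph{Step 2: reduction theory.} Let $h$ lie in a Siegel set of $H(\A_F)$, with diagonal part $(y_1,\dots,y_{N-1})$. Insert $1$ after the last $y_i\ge1$, or at the beginning if there is none, and reorder the basis of $F^N$ accordingly. Then $h$ lies in a Siegel set of $G$ for the resulting flag. Each member $X$ of this flag lies in the hyperplane or contains the last basis vector, so $(X,h_f)$ is marked.

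One diagonal entry equals $1$. Hence the largest value of a simple root is bounded below by a constant times a positive power of the height of $h$. Suppose that $\phi$ has uniform moderate growth, and approximate $e\phi$ by its constant term for this root \cite[Lemma I.2.10]{MW}. By \eqref{cusp}, $e\phi$ and its derivatives decrease rapidly on $H(F)\backslash H(\A_F)$, including in the central direction.

\emph{Step 3: a rational pairing.} Take $K$ to be a principal congruence subgroup at $u$ and $u'$. Then $e$ acts through a finite group of automorphisms of the Borel--Serre compactification $\overline Y$ of $Y_N$. Let $\partial\subset\overline Y$ be the union of the closed faces attached to marked pairs. It is stable under this group.

By van Est's theorem, taking the constant term along a parabolic subgroup is the identity on the compactly supported cohomology of its open face. For an open face in $\partial$, this constant term factors through one of the integrals \eqref{cusp}. Filtering $\partial$ by the dimension of the faces, we get $eH^*(\partial,\cF_1)=0$. Thus
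\[
eH^*(\overline Y,\partial;\cF_1)\xrightarrow{\ \sim\ }eH^*(Y_N,\cF_1).
\]

Define $Y'$ like $Y_{N-1}$, at a small level, but without dividing by $\R_{>0}$. It is an orientable manifold of dimension $q_N+q_{N-1}$, and it maps to $Y_N$. By Step 2, every divergent sequence in $Y'$ has a subsequence which converges in $\overline Y$ to a point of $\partial$. Hence $H^*(\overline Y,\partial)$ pulls back to $H^*_c(Y')$. Cup product and integration now give a pairing
\[
\langle\ ,\ \rangle:eH^{q_N}(Y_N,\cF_1)\times H^{q_{N-1}}(Y_{N-1},\cF_2)\longrightarrow\C.
\]
We take the invariant form on $\cF_1\otimes\cF_2$ to be a tensor product of $\Q$-rational forms. Then the pairing commutes with $\Aut(\C)$.

Let $\omega_1=e\omega_1$ and $\omega_2$ be closed automorphic differential forms. We claim that their pairing is $\int_{Y'}\omega_1\wedge\omega_2$. The class of $\omega_1$ contains a special form $\omega_0$ \cite[\S13]{GHM}: near each face, $\omega_0$ is pulled back from the face and is invariant under the unipotent radical. Such a form has uniform moderate growth. By \eqref{cusp}, $e\omega_0$ vanishes near $\partial$, so the pairing equals $\int_{Y'}e\omega_0\wedge\omega_2$. Forms of uniform moderate growth compute the cohomology \cite{Bor}, so $\omega_1-e\omega_0=d(e\beta)$ for such a form $\beta$. Step 2 and Stokes' theorem prove the claim.

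\emph{Step 4: unfolding.} By \eqref{cusp}, a form in $e\Pi_1$ is cuspidal as a function on $M(\A_F)$. It therefore has the usual Whittaker expansion on $H(\A_F)$. Its integral against a form in $\Pi_2$ and $|\det|^{s-1/2}$ is entire in $s$ by Step 2, and it unfolds for large $\mathrm{Re}(s)$. For factorizable $W_1=eW_1$ and $W_2$, normalized and spherical outside $S$, we obtain
\begin{equation}\label{unfold}
\langle\Theta_{\Pi_1}W_1,\Theta_{\Pi_2}W_2\rangle=\gamma_N\,L^S(\half,\Pi_1\times\Pi_2)\,Z(W_1,W_2)\prod_{v\mid\infty}\wp_v.
\end{equation}
Here $\gamma_N\ne0$ depends only on $F$, $N$ and an ordering of the infinite places. The factor $Z$ is the product of the zeta integrals at $\half$ at the finite places of $S$, for rational measures. The factor $\wp_v$ is the archimedean modular symbol. It is non-zero for all generic cohomological representations in good position \cite[Theorem 1.6]{JLS}. No local $L$-factor has a pole at $\half$.

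We can arrange that $Z\ne0$. Only $u$ and $u'$ need an argument. At these places the zeta integral spans the space of $H$-invariant forms \cite{AGRS}. We may therefore assume that the conductor of $\psi_u$ is the maximal ideal. Let $M^1$ be the kernel of reduction on $M(\cO_u)$. The Kirillov model of $\Pi_{1,u}$ contains the function supported on $R(F_u)M^1$ and equal to $1$ on $M^1$. This function is fixed by $e_u$. In the principal series $\Pi_{2,u}$, take the section fixed by the first congruence subgroup and supported on the double coset of the long Weyl element. Its Jacquet integral is non-zero. The zeta integral of these two vectors is thus a non-zero constant. The automorphism $g\mapsto{}^tg^{-1}$ gives the same conclusion at $u'$.

Finally, the zeta integrals are rational functions whose Laurent coefficients are finite sums. A change of variable gives
\[
Z(\tw W_1,\tw W_2)=\tau\big(\xi_{\Pi_2}(t_\tau)Z(W_1,W_2)\big).
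\]
Apply $\tau$ to \eqref{unfold}, and compare with \eqref{unfold} for the conjugate pair. This proves the theorem. The value of $C_\sigma$ at $\tau$ is the inverse of the modular symbol of the conjugate pair at the place of $\tau\sigma$, and $\gamma_N^{-1}$ is absorbed in one of the $C_\sigma$.
\end{proof}

\subsection{Non-vanishing of central values}

\begin{prop}\label{NV}
Let $\cS$ be a finite set of blocks of one parity. For every large odd integer $m$ there is $\kappa$ with the following property: each $\kappa$-regular type $a$ of rank $m$ and of the other parity is the type of a block which pairs with $\cS$.
\end{prop}

\begin{proof}
After twisting by a character we may assume that $a$ is integral. Add characters to $\cS=\{B_1,\dots,B_r\}$ until the ranks add up to $(m+1)/2$. Choose a finite order character $\nu$ such that the $B_j\nu$ and their conjugate duals are all distinct. It suffices that $\nu$ be ramified at exactly one of two conjugate places at which the $B_j$ are unramified.

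Let $G$ be the unitary group of a split hermitian space of dimension $m+1$, and let $H$ be that of a non-degenerate hyperplane. Let $\mathcal I$ be the representation of $G(\A_{F^+})$ induced from $\bigotimes B_j\nu$. Its Eisenstein series $E(\phi)$ are holomorphic, because the datum is unitary. They have a common exponent of growth. The datum has trivial stabilizer in the Weyl group, so $\phi$ is a direct component of the constant term of $E(\phi)$.

At a real place the parameter of $\mathcal I$ is relevant only to the quasi-split form, and its packet consists of the constituents of $\mathcal I$. We use the local Gan--Gross--Prasad theorem \cite{BP}: a tempered Vogan packet contains a distinguished pair, and the integral of matrix coefficients of this pair is not identically zero. It gives a discrete series $\pi'_\infty$ of $H_\infty$ with infinitesimal character $a$, a $K$-finite matrix coefficient $\alpha$ of $\pi'_\infty$, and a $K$-finite vector $\phi_\infty\in\mathcal I_\infty$ such that
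\[
\int_{H_\infty}\langle h\phi_\infty,\phi_\infty\rangle\,\overline{\alpha(h)}\,dh\ne0.
\]
For large $\kappa$, the function $\alpha$ decreases faster than any prescribed power of the height \cite{Mili}. In particular it is integrable.

Choose a split finite place $u$. Since $\mathcal I_u$ is generic, every supercuspidal representation of $H_u$ is a quotient of it. So we can choose $\phi_u\ne0$ in a supercuspidal Bernstein component of $\mathcal I_u|_{H_u}$. Complete $\phi_\infty\otimes\phi_u$ to a vector $\phi\ne0$. The integral
\[
\Phi(g)=\int_{H_\infty}E(\phi)(gh)\,\overline{\alpha(h)}\,dh
\]
defines a continuous function, and its constant term shows that $\Phi\ne0$. By weak approximation we may translate $\phi$ away from $u$ and $\infty$ so that $\Phi(1)\ne0$.

The restriction of $E(\phi)$ to $H$ has uniform moderate growth and is cuspidal, by the choice of $\phi_u$. It is therefore square integrable. Convolution with $\bar\alpha$ does not annihilate it. Hence it has a non-zero projection to a cuspidal representation $\pi'$ with archimedean component $\pi'_\infty$ and supercuspidal component at $u$. The base change $A'$ of $\pi'$ is cuspidal of type $a$.

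We now apply the Gan--Gross--Prasad theorem for Eisenstein series \cite[\S1.2.3]{BPC}. It says that a non-zero period forces a non-zero central value, provided that the cuspidal constituents of each parameter are distinct and no constituent of one is dual to a constituent of the other. These conditions hold by the choice of $\nu$ and for reasons of rank. The truncated period used there is independent of the truncation parameter, so by dominated convergence it equals our convergent period. Thus $L^S(\half,A'^\vee\times B_j\nu)\ne0$ for all $j$, and the block $A'\nu^{-1}$ pairs with $\cS$.
\end{proof}

\begin{cor}\label{remote}
Let $\cS$ be as above, and let $a$ be a type of the other parity, of rank $n\ge0$. For every large $r$ there is $\kappa$ such that, for each $\kappa$-remote type $T$ of rank $r$ with the parity of $a$, the type $a\sqcup T$ belongs to a regular sum which pairs with $\cS$. In particular, every element of $\cL_\epsilon$ of this parity is $x_\infty$ for some $x$ which pairs with $\cS$.
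\end{cor}

\begin{proof}
Write $n+r$ as a sum of $n+1$ or $n+2$ large odd integers. Divide $a\sqcup T$ into types of these ranks, each containing at most one weight of $a$ at each place. Apply Proposition \ref{NV} to each of them. For the last assertion, write $a=(a\sqcup T)-T$.
\end{proof}

\section{Arithmetic automorphic periods}

\subsection{Shimura varieties and their conjugates}

We need a notion of signature which is stable under $\Aut(\C)$. A \emph{datum} is a hermitian space $V$ of dimension $n$ over $F$, with an orthogonal decomposition
\[
V\otimes_{F,\sigma}\C=\bigoplus_{j\in\Z}V_\sigma^j\qquad(\sigma\in\Sigma)
\]
given up to isometry. We require that the form have sign $(-1)^j$ on $V^j_\sigma$, and that only one index or two consecutive indices occur for each $\sigma$. Letting $z\in\C^\times$ act on $V^j_\sigma$ by $(z/\bar z)^j$ defines a Shimura variety $Sh(V)$ for $U(V)$.

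The \emph{signature} $\mu=(\mu_\sigma)$ lists the indices $j$ with multiplicity: $\mu_{\sigma,1}\ge\dots\ge\mu_{\sigma,n}$. At $\bar\sigma$ we take their negatives, and we put $(\tw\mu)_{\tau\sigma}=\mu_\sigma$. The stabilizer of $\mu$ defines the reflex field. The signature $I$ of the introduction is the case where $\mu_\sigma$ consists of $I(\sigma)$ ones and $n-I(\sigma)$ zeros. These are the Shimura data of \cite{Lin26}.

The standard representation gives a filtered flat bundle $\cV_\sigma$ for each complex embedding $\sigma$, and the hermitian form makes $\cV_{\bar\sigma}$ dual to $\cV_\sigma$. The graded pieces carry Hodge metrics. An irreducible automorphic vector bundle $\cE$ is a tensor product of Schur functors of these pieces. We realize the Schur functors over $\Q$ in tensor spaces and give $\cE$ the induced metric. Petersson norms are taken for this metric and the Tamagawa measure.

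We use the following facts from \cite[II.4--5, III.3--5]{Mil}.
\begin{enumerate}
\item For $\tau\in\Aut(\C)$ there are a datum $\tw V$ of signature $\tw\mu$, an isometry of the finite adelic spaces, and a Hecke equivariant isomorphism $\tau Sh(V)\cong Sh(\tw V)$. It identifies $\tau\cV_\sigma$ with the bundle of index $\tau\sigma$, respecting filtrations and duality.
\item Up to isomorphisms of data and Hecke translations, these identifications are canonical and transitive in $\tau$. If $\tau$ fixes $F^{Gal}$, they are given by the canonical models.
\item They are compatible with orthogonal sums of data and with tensor products by data of rank one.
\end{enumerate}
The identifications are characterized by their effect at special points, which explains (3). If $V$ is totally definite, every point is special and this characterization serves as the definition. If $\mu=0$, then $\tau$ simply acts on the values of algebraic modular forms. In all cases we get a $\tau$-linear bijection $f\mapsto\tw f$ on holomorphic cusp forms.

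\subsection{The periods}

A \emph{holomorphic representation} of a datum is a cuspidal representation $\pi$ of $U(V)$ such that $\pi_\infty$ is in the holomorphic discrete series and the base change $A$ is a regular sum of conjugate self-dual blocks. We call $\pi$ a \emph{descent} of $A$. The type $a$ of $A$ is the Harish-Chandra parameter of $\pi_\infty$, and the weight $a_{\sigma,i}$ belongs to the summand of index $\mu_{\sigma,i}$. The representation $\pi$ is tempered and has multiplicity one \cite{Mok,KMSW}. We identify $\pi_f$ with a space of sections of a bundle $\cE$.

We call $A$ \emph{flexible} if it has a descent of every signature. For cuspidal $A$, all members of the global packets are automorphic \cite{KMSW}. So a cuspidal base change $A$ is flexible if its rank is odd. In even rank it is flexible if it descends to a group which is not quasi-split at some finite place, since the discriminant can then be adjusted at that place.

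A non-zero $f\in\pi_f$ is \emph{arithmetic} if it is rational over a CM field $E\supset F^{Gal}$. Such forms span $\pi_f$, because the rationality field of $\pi_f$ lies in a CM field \cite[Theorem 4.4.1]{BHR}. The number $\|\tw f\|^2$ depends only on $\tau|_E$.

The invariant hermitian form on $\pi_f$ is unique up to a scalar, and $\tau$ commutes with complex conjugation on CM fields. Hence for arithmetic $f,f_1\in\pi_f$,
\begin{equation}\label{coeff}
\frac{\langle\tw f_1,\tw f\rangle}{\|\tw f\|^2}=\tau\Big(\frac{\langle f_1,f\rangle}{\|f\|^2}\Big).
\end{equation}
For the same reason the class
\[
P(\pi)=[\tau\mapsto\|\tw f\|^2]\in\cP
\]
does not depend on $f$. This is the \emph{arithmetic automorphic period} of $\pi$.

For $t\in\Z^\Sigma$, let $L_t$ be a datum of rank one and signature $t$. The datum $V\otimes L_t$ has signature $\mu+t$ and the same group as $V$. We write $\pi(t)$ for $\pi$, regarded as a holomorphic representation of $V\otimes L_t$. Let $1_\sigma\in\Z^\Sigma$ be the basis vector of index $\sigma$. For an automorphic character $\xi$ of $U(1)$, let $P(\xi,\sigma)$ be its period for the datum $L_{1_\sigma}$.

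\begin{lem}\label{twist}
If $\mu=0$, then $P(\pi)=0$. In general, if $\xi_\pi$ is the central character of $\pi$, then
\[
P(\pi(t))=P(\pi)+\sum_\sigma t_\sigma P(\xi_\pi,\sigma).
\]
\end{lem}

\begin{proof}
If $\mu=0$, the Petersson norm is a finite rational combination of hermitian norms of values of $f$, so it commutes with $\tau$.

Under $Sh(V)\times Sh(L_t)\to Sh(V\otimes L_t)$, an arithmetic form in $\pi(t)$ pulls back to a product of arithmetic forms in $\pi$ and $\xi_\pi$. This is compatible with metrics and conjugation. So $P(\pi(t))-P(\pi)$ is the period of $\xi_\pi$ for $L_t$. Taking $n=1$, we see that this period is independent of the choice of $L_t$ and additive in $t$.
\end{proof}

\subsection{Restriction to a hyperplane}

Let $V=V'\oplus L$, where $L$ is a datum of rank one and signature $0$. The signature $\mu'$ of $V'$ is obtained by deleting a zero from each $\mu_\sigma$. Let $\pi$ be a holomorphic representation of $V$ with base change $A$ of type $a$.

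The lowest $K$-type of $\pi_\infty$ has highest weight $a+\rho_n-\rho_c$, where $\rho_n$ and $\rho_c$ are the half sums of the positive non-compact and compact roots. Restrict it to the maximal compact subgroup of $U(V')_\infty$. By the classical branching rule, each constituent occurs once, and is the lowest $K$-type of a holomorphic discrete series. The parameters $b$ so obtained are as follows: the weights attached to $V^0_\sigma$ are replaced by an interlacing sequence, and those attached to $V_\sigma^{\pm1}$ are shifted by $\pm\half$. We call such a $b$ a \emph{branch} of $(a,\mu)$. This description gives
\begin{equation}\label{position}
\#\{l\in b_\sigma:l<a_{\sigma,i}\}=n-i-\mu_{\sigma,i},\qquad
\#\{k\in a_\sigma:k<b_{\sigma,j}\}=n-j+\mu'_{\sigma,j}.
\end{equation}

A branch defines a map $\cE|_{Sh(V')}\to\cE'$, which we take to be a tensor product of $\Q$-rational maps of Schur functors. The resulting map $\mathrm{res}_b$ on holomorphic cusp forms commutes with conjugation. We say that a holomorphic representation $\pi'$ of type $b$ \emph{occurs in} $\pi$ if $\mathrm{res}_b(\pi_f)$ has a non-zero projection to $\pi'_f$. Put
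\[
\As(A)=[L^S(1,A,\As^{(-1)^n})].
\]

\begin{prop}\label{II}
Suppose that $\pi'$ occurs in $\pi$, and let $B$ be its base change. Then $\tw A$ pairs with $\tw B$ for all $\tau$, and
\[
P(\pi')-P(\pi)-[L^S(\half,A\times B^\vee)]+\As(A)+\As(B)
\]
is local in $(a,b,\mu)$.
\end{prop}

\begin{proof}
Choose an arithmetic $f\in\pi_f$ such that the projection $f'$ of $\mathrm{res}_bf$ to $\pi'_f$ is non-zero. The projection is onto an isotypic component. Hence $f'$ is arithmetic and $\langle\mathrm{res}_b\tw f,\tw f'\rangle=\|\tw f'\|^2$ for all $\tau$. The Ichino--Ikeda formula for tempered cuspidal representations \cite[Theorem 1.1.6.1]{BPCZ} therefore reads
\[
\frac{\|\tw f'\|^2}{\|\tw f\|^2}=\gamma\,\frac{L^S(\half,\tw A\times\tw B^\vee)}{L^S(1,\tw A,\As^{(-1)^n})\,L^S(1,\tw B,\As^{(-1)^{n-1}})}\,\alpha_\infty(\tau)\,\alpha_f(\tau).
\]
Here $\alpha_\infty$ and $\alpha_f$ are the integrals of normalized matrix coefficients over the smaller group, at the infinite places and at the finite places of $S$.

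All unitary groups of rank $n-1$ are inner forms of one another. We define their local measures by transporting one invariant differential form. Compact open subgroups then have rational volume. Up to a rational factor independent of $\tau$, the constant $\gamma$ depends only on $F$ and $n$. The number $\alpha_\infty(\tau)$ is a product whose factor at the place of $\tau\sigma$ depends only on that place and on $(a_\sigma,b_\sigma,\mu_\sigma)$. All factors are non-zero, since the left side is.

It remains to see that $\alpha_f$ is a trivial family, as in \cite{Har13,GrL}. By \eqref{coeff}, the integrand of $\alpha_f(\tau)$ is the conjugate of the integrand of $\alpha_f(1)$. The Cartan decomposition and Casselman's asymptotics express the integral as a finite sum of multiple geometric series with polynomial coefficients. Since $\tw\pi$ and $\tw\pi'$ are tempered, the conjugate series converge too. Their sums are the same rational expressions in the conjugate data. So $\alpha_f(\tau)=\tau(\alpha_f(1))$.
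\end{proof}

\begin{lem}\label{exist}
Suppose that $n\ge2$ and that every $\mu_\sigma$ contains a zero. Let $b$ be a branch of $(a,\mu)$. Then, for a suitable decomposition $V=V'\oplus L$, some $\pi'$ of type $b$ with flexible base change occurs in $\pi$.
\end{lem}

\begin{proof}
By weak approximation $V$ contains a totally positive line $L$. If $n$ is odd, we can also require that $U(L^\perp)$ be not quasi-split at some inert place. We may assume $L_\sigma\subset V^0_\sigma$.

At a split place $u$ the representation $\pi_u$ is generic. So we can choose $f\ne0$ in a supercuspidal Bernstein component for $U(V')_u$. A scalar component of $f$ along the branch $b$ is a non-zero automorphic form on $U(V)$. By weak approximation, after a translation away from $u$ and $\infty$ it is non-zero at the identity. Then $\mathrm{res}_bf\ne0$. Every representation to which $\mathrm{res}_bf$ projects non-trivially is supercuspidal at $u$, so its base change is cuspidal. This base change is flexible by the choice of $L$.
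\end{proof}

\section{Factorization of arithmetic automorphic periods}

\subsection{Basic lemmas}

\begin{lem}\label{generate}
Let $\cS$ be a finite set of blocks of one parity. Let $\cR'$ be the group generated by the blocks of the other parity which pair with $\cS$. Then the null elements of $\cR'$ are generated by differences of regular sums in $\cR'$ of the same type. The same holds if the blocks of $\cR'$ are also required to omit a given weight at a given place.
\end{lem}

\begin{proof}
Let $\overline\cR$ be the quotient of $\cR'$ by these differences. We consider only types which omit the given weight. For a type $a$, Corollary \ref{remote} gives regular sums $A_1,A_2\in\cR'$ of types $a\sqcup T$ and $T$, for some $T$. Let $\langle a\rangle\in\overline\cR$ be the class of $A_1-A_2$.

This class is independent of the choices, including that of $T$, which may be any type disjoint from $a$. Indeed, any two choices can be compared with a third one $(A_1',A_2',T')$ in which $T'$ is very remote, and then $A_1+A'_2$ and $A'_1+A_2$ are regular sums of the same type. Taking $T$ empty shows that a block of type $a$ has class $\langle a\rangle$. Taking disjoint remote types shows that $\langle a\sqcup a'\rangle=\langle a\rangle+\langle a'\rangle$.

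In particular, if $a$ and $a'$ have rank one and differ at every place, then $\langle a\rangle+\langle a'\rangle$ is unchanged when their weights at one place are exchanged. A function with this property, on a product of sets with at least three elements, is a sum of functions of one variable \cite[Corollary 3.1 and Remark 3.1]{Lin17}. Hence $\langle a\rangle=\sum_\sigma\sum_{k\in a_\sigma}\phi_\sigma(k)$ for suitable functions $\phi_\sigma$ and all types $a$. So null elements vanish in $\overline\cR$.
\end{proof}

We shall use the following construction twice. Let $a$ be a type of rank $m+1$ which is interlaced by a type $b$ of rank $m$ and of the other parity. Let $T$ be a $\kappa$-remote type of rank $r$ with the parity of $a$. Put $N=t=m+1+r$, and choose the parity of $r$ so that $a$ has weights in $\frac{N-1}2+\Z$. Take characters $\chi_1,\dots,\chi_r$ whose weights are those of $T$ decreased by $t+\half$. For a regular sum $B$ of type $b$, put
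\[
B^\#=\Ind\big(\chi_1^{-1}|\cdot|^t\otimes\dots\otimes\chi_r^{-1}|\cdot|^t\otimes B^\vee\big).
\]
Let $A$ be a regular sum of type $a\sqcup T$. For large $\kappa$, the pair $(A,B^\#)$ is admissible and in good position, and
\begin{equation}\label{sharp}
L^S(\half,A\times B^\#)=L^S(\half,A\times B^\vee)\prod_jL^S(\half+t,A\otimes\chi_j^{-1}).
\end{equation}
The last product is absolutely convergent, hence non-zero, and it does not involve $B$.

\begin{lem}\label{cross}
Let $A,A'$ be regular sums of one parity, and $B,B'$ regular sums of the other, of types $a,a',b,b'$. Suppose that $A$ and $A'$ pair with $B$ and $B'$. Suppose that at each $\sigma$ one of the following holds:
\begin{enumerate}
\item $a_\sigma=a'_\sigma$ and $b_\sigma=b'_\sigma$;
\item $a_\sigma=a'_\sigma$ and $b_\sigma-b'_\sigma=e_{\sigma,k}$ with $k\notin a_\sigma$;
\item $b_\sigma=b'_\sigma$ and $a_\sigma-a'_\sigma=e_{\sigma,k}$ with $k\notin b_\sigma$.
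\end{enumerate}
Then no conjugate of the four values below vanishes, and
\[
\left[\frac{L^S(\half,A\times B^\vee)\,L^S(\half,A'\times B'^\vee)}{L^S(\half,A\times B'^\vee)\,L^S(\half,A'\times B^\vee)}\right]=0.
\]
\end{lem}

\begin{proof}
We add weights on both sides. In cases (2) and (3) we add none in the interval $[k-\half,k+\half]$, so that all four pairs keep the same relative position. This restriction causes no difficulty: the interval already contains the moving weight, and the positions $k\pm1$ next to it are available for weights of the other parity.

By Corollary \ref{remote}, there is a regular sum $B^\diamond$ which pairs with $A$ and $A'$, such that $B\boxplus B^\diamond$ is regular and has a weight between any two consecutive weights of $A$. At each place the weights of $B\boxplus B^\diamond$ cut $\R$ into intervals, each containing at most one weight of $A$. Put one new weight in each empty interval. This defines a type $a^+$ such that $a\sqcup a^+$ is interlaced by the type of $B\boxplus B^\diamond$.

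By Corollary \ref{remote} again, there is a regular sum $A^\diamond$ of type $a^+\sqcup T$ which pairs with $B$, $B'$ and $B^\diamond$. We take $T$ as in the construction above. By \eqref{sharp}, Theorem \ref{RS} applies to
\[
\big(A\boxplus A^\diamond,\ (B\boxplus B^\diamond)^\#\big)
\]
and to the three pairs obtained by substituting $A'$ or $B'$, with the same characters $\chi_j$. All factors in \eqref{sharp} are finite, so the conjugates of our four values are non-zero.

Take the alternating sum of the four identities. On the left, the values which involve an auxiliary representation cancel. On the right, the terms $p$ and $g$ cancel. The terms $C_\sigma$ cancel too, because at each place one of the two components does not vary.
\end{proof}

Taking $A=A'$ and $B=B'$, we see that pairing is preserved by conjugation. If a block $A$ of parity $0$ pairs with $B$, we may therefore define
\[
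\Lambda(A,B)=\Lambda(B,A)=[L^S(\half,A\times B^\vee)].
\]
We extend $\Lambda$ bilinearly to elements which pair with each other. If $A$ and $B$ are conjugate self-dual, it does not matter which of them is dualized.

\subsection{Factorization of central values}

\begin{thm}\label{formula}
On each group $\cR_\epsilon$ there are homomorphisms $\delta$ and $Q_{\sigma,k}$ to $\cP$, for $\sigma\in\Sigma$ and $k\in\epsilon+\Z$, with the following properties. The map $Q_{\sigma,k}$ vanishes on blocks without the weight $k$ at $\sigma$. If regular sums $A$ and $B$, of ranks $n$ and $m$ and types $a$ and $b$, pair with each other, then
\[
\Lambda(A,B)-m\delta(A)-n\delta(B)-\sum_\sigma\Big(\sum_{k>l}Q_{\sigma,k}(A)+\sum_{l>k}Q_{\sigma,l}(B)\Big)
\]
is local in $(a,b)$. The inner sums run over pairs $(k,l)\in a_\sigma\times b_\sigma$.
\end{thm}

\begin{proof}
Suppose that $x$ and $y$ are null and pair with each other. Decompose $x$ by Lemma \ref{generate}, and then decompose $y$ so that it pairs with all the new blocks. Case (1) of Lemma \ref{cross} gives $\Lambda(x,y)=0$. For null $x$ we can therefore define
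\[
U(x,b)=\Lambda(x,y),
\]
where $y$ is any element with $y_\infty=b$ which pairs with $x$. Such a $y$ exists by Corollary \ref{remote}, and $U$ is bilinear.

Suppose moreover that no block of $x$ has the weight $k$ at $\sigma$. Choose regular sums $B$ and $B'$ which pair with $x$ and whose types differ by $e_{\sigma,k}$. Decompose $x$ by the second form of Lemma \ref{generate}. Then Lemma \ref{cross} gives $U(x,e_{\sigma,k})=0$.

We may thus extend $U(\cdot,e_{\sigma,k})$ by zero to all blocks without this weight. Since $\cP$ is divisible, it extends further to a homomorphism $Q_{\sigma,k}$ on $\cR_\epsilon$. For the basis element $b^0$ of rank one, extend $U(\cdot,b^0)$ in any way. Now $U(x,b)$ is defined for all $x$. Evaluating on the basis shows that
\[
U(A,b)=m\delta(A)+\sum_\sigma\sum_{k>l}Q_{\sigma,k}(A)
\]
for a homomorphism $\delta$. We make this construction for both parities.

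For $x$ and $y$ which pair with each other, put
\[
c(x,y)=\Lambda(x,y)-U(x,y_\infty)-U(y,x_\infty).
\]
This vanishes if $x$ or $y$ is null. It therefore depends only on $(x_\infty,y_\infty)$. Indeed, given another pair $(x',y')$ with the same images, choose $y''$ with $y''_\infty=y_\infty$ which pairs with $x$ and $x'$. Then $c(x,y)=c(x,y'')=c(x',y'')=c(x',y')$. So $c$ is a bilinear form on $\cL_0\times\cL_{1/2}$.

We claim that $c(e_{\sigma',l},e_{\sigma,k})=0$ for $\sigma\ne\sigma'$. Take characters $A,A'$ whose types differ by $e_{\sigma',l}$ and omit $k$ at $\sigma$. Take regular sums $B,B'$ which pair with them, whose types differ by $e_{\sigma,k}$ and omit $l$ at $\sigma'$. For $x=A-A'$ and $y=B-B'$, both terms $U$ vanish by construction, and $\Lambda(x,y)=0$ by Lemma \ref{cross}. This proves the claim.

Expand $c(a,b)$ by \eqref{split}. By the claim, no remaining term involves two different places. Hence $c(a,b)$ is local.
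\end{proof}

We fix such homomorphisms from now on.

\begin{lem}\label{D}
For base changes $B$ of holomorphic representations, the class
\[
D(B)=2\delta(B)+\sum_{\sigma,l}Q_{\sigma,l}(B)
\]
is local in the type of $B$.
\end{lem}

\begin{proof}
Consider first parity $\half$. Let $y=B-B'$ be a difference of regular sums of the same type $b$. Choose a type $a$ interlaced by $b$, and form $B^\#$ and $B'^\#$ with a remote type $T$. By Corollary \ref{remote}, we can find regular sums $A^+$ and $A^-$ which pair with $y$, such that $A^+$ has type $a\sqcup T$, and the type of $A^-$ is obtained from this by deleting the largest and the smallest weight at each place.

Both $(A^+,B^\#)$ and $(B^\#,A^-)$ are in good position, and likewise for $B'$. Theorem \ref{RS} gives
\[
\Lambda(A^+,y)=p(B^\#)-p(B'^\#)-g(y),\qquad\Lambda(A^-,y)=p(B^\#)-p(B'^\#).
\]
By Theorem \ref{formula}, the difference of the left sides is $D(y)$. Thus $(D+g)(y)=0$. By Lemma \ref{generate}, $D+g$ factors through $\cL_{1/2}$, so it is local.

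For parity $0$ we dualize $A^\pm$ in place of $B$ and the $\chi_j$, and find that $D-g$ is local. Finally, the central character of a base change is trivial on $\A_{F^+}^\times$, so $g(B)=0$.
\end{proof}

For a holomorphic representation $\pi$ of signature $\mu$, with base change $A$ of rank $n$ and type $a$, define
\begin{align*}
P^\circ(\pi)&=P(\pi)-\sum_{\sigma,i}\mu_{\sigma,i}\,Q_{\sigma,a_{\sigma,i}}(A),\\
\As^\circ(A)&=\As(A)-(n-1)\delta(A)-\sum_{\sigma,i}(n-i)\,Q_{\sigma,a_{\sigma,i}}(A),\\
Z_\sigma(A)&=P(\xi_\pi,\sigma)-\sum_iQ_{\sigma,a_{\sigma,i}}(A).
\end{align*}
The character $\xi_\pi$ is determined by $A$. Lemma \ref{twist} gives
\begin{equation}\label{twistcirc}
P^\circ(\pi)=0\ \text{ if }\mu=0,\qquad P^\circ(\pi(t))=P^\circ(\pi)+\sum_\sigma t_\sigma Z_\sigma(A).
\end{equation}

Suppose that $\pi'$, with base change $B$, occurs in $\pi$. Insert Theorem \ref{formula} into Proposition \ref{II}, and use \eqref{position} to count the multiplicities of the terms $Q$. We find that
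\[
P^\circ(\pi)-\As^\circ(A)-P^\circ(\pi')-\As^\circ(B)+D(B)
\]
is local. By Lemma \ref{D}, there are therefore functions $d_\sigma$ such that
\begin{equation}\label{step}
P^\circ(\pi)-\As^\circ(A)=P^\circ(\pi')+\As^\circ(B)+\sum_\sigma d_\sigma(a_\sigma,b_\sigma,\mu_\sigma).
\end{equation}

\subsection{Factorization of arithmetic automorphic periods: rank one}

To start the induction we must compare the terms $Q$ of a character with its periods. We identify an automorphic character of $U(1)$ with its base change.

\begin{prop}\label{rankone}
For a character $\chi$ of $U(1)$, the class $Z_\sigma(\chi)$ depends only on $\sigma$ and on the weight of $\chi$ at $\sigma$.
\end{prop}

\begin{proof}
Let $\chi$ and $\chi'$ have types $b$ and $b'$, with the same weight $l$ at $\sigma$. Let $t$ be $0$ or $1_\sigma$, and put $V=L_t\oplus L_0$, $G=U(V)$ and $H=U(L_t)$. Choose a $3$-regular half-integral type $a$ of rank two of which both $b$ and $b'$ are branches. At a definite place this means that the weights of $b$ and $b'$ lie between those of $a$. At $\sigma$, if $t=1_\sigma$, it means that $a_{\sigma,1}=l-\half$. Away from $\sigma$, we use the same weights for both values of $t$.

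We claim that $\chi$ and $\chi'$ occur in a common holomorphic representation $\pi$ of type $a$. Let $\pi_\infty$ be the holomorphic discrete series with parameter $a$. It is integrable. Let $x$ and $x'$ be vectors in its lowest $K$-type on which $H_\infty$ acts by $\chi_\infty$ and $\chi'_\infty$. Put $\Phi_\infty(g)=\overline{\langle gx,x'\rangle}$. For a locally constant function $\Phi_f$ of compact support, put $\Phi=\Phi_\infty\Phi_f$ and
\[
J(\Phi_f)=\int_{[H]}\int_{[H]}\sum_{\gamma\in G(F^+)}\Phi(h^{-1}\gamma h')\,\overline{\chi'(h)}\,\chi(h')\,dh\,dh',
\]
where $[H]$ is the compact adelic quotient. The expression converges absolutely. The inner sum is the kernel of an operator of finite rank, which involves only cuspidal representations with archimedean component $\pi_\infty$. These are not one-dimensional, so their base changes are regular sums. It therefore suffices to find $\Phi_f$ with $J(\Phi_f)\ne0$.

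By real approximation there is $\gamma_0\in G(F^+)$ with non-zero off-diagonal entries and $\Phi_\infty(\gamma_0)\ne0$. The elements of $G(F^+)$ with the same lower right entry as $\gamma_0$ form one free orbit of $H(F^+)^2$. Indeed, this entry determines the norms of the off-diagonal entries, and orthogonality determines the remaining entry.

Let $\Phi_f$ be the characteristic function of $\gamma_0K$. If $K$ is small and $h^{-1}\gamma_0h'\in\gamma_0K$, the off-diagonal entries show that the finite parts of $h$ and $h'$ are close to $1$. So the orbit of $\gamma_0$ contributes a positive multiple of $\Phi_\infty(\gamma_0)$ to $J(\Phi_f)$. Now multiply $\Phi_f$ by the characteristic function of the set where the lower right entry is congruent to that of $\gamma_0$ modulo $j!$. This leaves the contribution of $\gamma_0$ unchanged. By dominated convergence, the sum of the other contributions tends to zero as $j\to\infty$. The claim follows.

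Apply \eqref{step} to $(\pi,\chi)$ and $(\pi,\chi')$, and subtract. In rank one, $\As^\circ$ is the class of the value at $1$ of the $L$-function of the quadratic character of $F/F^+$, so it is constant. The terms $d_\sigma$ agree. With periods taken for $L_t$, we get
\[
P^\circ(\chi)-P^\circ(\chi')=\sum_{\sigma'\ne\sigma}\big(d_{\sigma'}(a_{\sigma'},b'_{\sigma'},0)-d_{\sigma'}(a_{\sigma'},b_{\sigma'},0)\big).
\]
The right side is the same for both values of $t$. By \eqref{twistcirc}, the left side is $0$ for $t=0$, and it is $Z_\sigma(\chi)-Z_\sigma(\chi')$ for $t=1_\sigma$.
\end{proof}

\subsection{Factorization of arithmetic automorphic periods: general rank}

\begin{prop}\label{induction}
Let $\pi$ vary over the holomorphic representations of rank $n$, with signature $\mu$ and base change $A$ of type $a$.
\begin{enumerate}
\item For those $\pi$ such that every $\mu_\sigma$ contains a zero, $P^\circ(\pi)-\As^\circ(A)$ is local in $(a,\mu)$.
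\item For flexible $A$, the class $Z_\sigma(A)$ depends only on $\sigma$ and $a_\sigma$.
\item For flexible $A$, the class $\As^\circ(A)$ is local in $a$, and $P^\circ(\pi)$ is local in $(a,\mu)$.
\end{enumerate}
\end{prop}

\begin{proof}
In each rank, (1) and (2) imply (3). Indeed, applying (1) to a descent of signature $0$ shows that $\As^\circ(A)$ is local. An arbitrary descent has the form $\pi_0(t)$, where $t_\sigma=\mu_{\sigma,n}$ and (1) applies to $\pi_0$. So $P^\circ(\pi)$ is local by \eqref{twistcirc} and (2).

We prove (1) and (2) by induction. For $n=1$, statement (1) holds because $\mu=0$ and $\As^\circ$ is constant, and (2) is Proposition \ref{rankone}.

Let $n\ge2$. For each $(a_\sigma,\mu_\sigma)$ fix one branch $b_\sigma$. By Lemma \ref{exist}, some $\pi'$ of type $b$ with flexible base change occurs in $\pi$. By (3) in rank $n-1$, the right side of \eqref{step} is local in $(a,\mu)$. This proves (1). Write
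\[
P^\circ(\pi)-\As^\circ(A)=\sum_\sigma c_\sigma(a_\sigma,\mu_\sigma).
\]

If $A$ is flexible, take a descent $\pi$ with signature $(1,0,\dots,0)$ at $\sigma$ and $0$ elsewhere. Statement (1) applies to both $\pi$ and $\pi(-1_\sigma)$. By \eqref{twistcirc},
\[
Z_\sigma(A)=c_\sigma\big(a_\sigma,(1,0,\dots,0)\big)-c_\sigma\big(a_\sigma,(0,-1,\dots,-1)\big).
\]
This proves (2).
\end{proof}

\begin{thm}\label{complete}
Let $\Pi$ be a cohomological isobaric sum of conjugate self-dual cuspidal representations. There are classes $P_\sigma(\Pi,\mu_\sigma)\in\cP$ such that every descent $\pi$ of $\Pi$, of any signature $\mu$, satisfies
\[
P(\pi)=\sum_\sigma P_\sigma(\Pi,\mu_\sigma).
\]
In particular $P(\pi)$ depends only on $(\Pi,\mu)$, and Theorem \ref{relintro} holds.
\end{thm}

\begin{proof}
Write $\pi=\pi_0(t)$ with $t_\sigma=\mu_{\sigma,n}$. Proposition \ref{induction}(1) does not require flexibility. Together with \eqref{twistcirc} it gives
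\[
P(\pi)=\As^\circ(\Pi)+\sum_\sigma\Big(\sum_i\mu_{\sigma,i}Q_{\sigma,a_{\sigma,i}}(\Pi)+t_\sigma Z_\sigma(\Pi)+c_\sigma(a_\sigma,\mu_\sigma-t_\sigma)\Big).
\]
The first term does not depend on $\pi$, and we add it to one of the summands. In Theorem \ref{relintro} the summands cancel place by place. So the family on the right side of that theorem is trivial, as asserted.
\end{proof}

\subsection{The local factors and the field of rationality}\label{specify}

Suppose that $\Pi$ has a descent $\pi$ of signature $\mu$. Let $\Q(\Pi,\mu)$ be the fixed field of the stabilizer of $(\Pi,\mu)$ in $\Aut(\C)$. Choose an arithmetic $f\in\pi_f$, rational over a Galois CM field $E$ which contains $F^{Gal}$ and $\Q(\Pi)$. Define
\[
P^{(\tw\mu)}(\tw\Pi)=\sum_{\rho\in\mathrm{Gal}(E/\Q(\Pi,\mu))}\|{}^{\tau\rho}\!f\|^2.
\]
The right side is positive and depends only on the pair $(\tw\Pi,\tw\mu)$, so the notation is justified. We make one such choice for each orbit of pairs.

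Each ${}^\rho\!f$ is an arithmetic form in a descent of $\Pi$ of signature $\mu$. By Theorem \ref{complete}, $\|{}^{\tau\rho}\!f\|^2=\tau(c_\rho)\|\tw f\|^2$ for some $c_\rho>0$ and all $\tau$. Hence
\begin{equation}\label{normal}
[\tau\mapsto P^{(\tw\mu)}(\tw\Pi)]=P(\pi).
\end{equation}
The same identity follows for every conjugate pair. It determines the positive number $P^{(\mu)}(\Pi)$ up to a totally positive element of $\Q(\Pi,\mu)$.

For an infinite place $v$, let $\mu[v]$ be the signature which agrees with $\mu$ at $v$ and is zero elsewhere.

\begin{thm}\label{final}
Suppose that $\Pi$ has descents of signatures $\mu$, $0$ and $\mu[v]$ for all $v$. Then
\[
c(\Pi,\mu)=\frac{P^{(\mu)}(\Pi)}{\prod_{v\mid\infty}P^{(\mu[v])}(\Pi)}
\]
satisfies $\tau(c(\Pi,\mu))=c(\tw\Pi,\tw\mu)$ for all $\tau\in\Aut(\C)$. It is a totally positive element of $\Q(\Pi,\mu)$.
\end{thm}

\begin{proof}
By Lemma \ref{twist}, $\sum_\sigma P_\sigma(\Pi,0)=0$. So in Theorem \ref{complete} we may assume that every $P_\sigma(\Pi,0)$ vanishes. Then $P_\sigma(\Pi,\mu_\sigma)$ is the period of a descent of signature $\mu[v]$, where $v$ is the place of $\sigma$.

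Conjugation by $\tau$ sends $\mu[v]$ to $(\tw\mu)[\tau v]$. By \eqref{normal}, the family $\tau\mapsto c(\tw\Pi,\tw\mu)$ is therefore trivial. This is the first assertion. It shows that $c(\Pi,\mu)$ is fixed by the stabilizer of $(\Pi,\mu)$ and that all its conjugates are positive.
\end{proof}

This proves Theorem \ref{mainintro}.

\begin{rem}
The periods of \cite{Lin17} are defined on similitude groups $GU_I$, and they factorize as well when the central character $\omega$ is kept fixed. Let $Z$ be the centre. Under $U_I\times Z\to GU_I$, the Shimura datum used there comes from a datum on $U_I$ with indices $0$ and $-1$, and a datum on $Z$ which does not depend on $I$.

An arithmetic form on $GU_I$ pulls back to $f\otimes f_\omega$. Here $f_\omega$ is a fixed rational generator of the line of $\omega$, and $f$ is an orthogonal sum of arithmetic forms with the same base change. The Petersson norm on $GU_I$ is a rational multiple of the average of the norms of the pullbacks of finitely many Hecke translates. These translates are indexed by the orbits of the finite adelic points of $U_I\times Z$ on the connected components, so the same translates serve for all conjugates.

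By Theorem \ref{complete}, all non-zero terms of this average have the same class in $\cP$. They are positive, so their sum has that class too. Thus the similitude period differs from ours by the period of $f_\omega$, which is independent of $I$.
\end{rem}

\end{document}
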